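\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Af{\mathbb{A}}
\def\dd{\partial}
\def\e{\varepsilon}
\def\z{\zeta}
\def\re{{\rm Re}\,}
\def\tr{{\rm tr}}
\def\fp{{\rm fp}}
\def\rank{{\rm rk}\,}
\def\supp{{\rm supp}\,}
\def\vol{{\rm vol}}
\def\sB{\mathsf{B}}
\def\sM{\mathsf{M}}
\def\sS{\mathsf{S}}
\def\sms{\mathsf{s}}
\def\Ww{\mathcal{W}}
\def\Hh{\mathcal{H}}
\def\Gg{\mathcal{G}}
\def\Ee{\mathcal{E}}
\def\Tt{\mathcal{T}}
\def\noi{\noindent}

\begin{document}

\title[Zeta determinants as finite parts]
{A finite-part expansion for zeta functions and determinants on
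triangulated manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Riemannian manifold of any dimension we determine, at
every point of the complex plane, the asymptotics under subdivision
of the zeta function of the combinatorial Hodge Laplacian. Each
Laurent coefficient of the continuum zeta function is the finite part
of a finite sum, up to a local term. In particular, up to a local
term, the zeta determinant is the constant in the expansion of a
finite-dimensional determinant, and it governs the weighted number of
spanning trees.
\end{abstract}

\maketitle

\section*{Introduction}

Let $Q$ be an invertible elliptic operator of order $q>0$, with a
spectral cut, on a closed manifold $M$ of dimension $n$. Paycha and
Scott \cite{PS} expressed every Laurent coefficient of the zeta
function of $Q$ as the finite part of a divergent integral over the
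cotangent fibres, plus a locally determined correction. The
correction is absent where $Q^{-s}$ has non-integer order, and one
then recovers the canonical trace of \cite{KV}. For the determinant
their formula reads
\begin{equation}\label{e:PS}
\log{\det}_\z Q=\int_M dx\,\Big({\rm TR}_x(\log Q)
-\frac1{2q}\,{\rm res}_{x,0}(\log^2Q)\Big).
\end{equation}

The cut-off behind \eqref{e:PS} is imposed on a symbol. It does not
replace $Q$ by a matrix, so \eqref{e:PS} does not say how
$\det_\z Q$ is related to any actual determinant. The concrete way to
obtain one is to triangulate $M$. This is the regularization of
lattice field theory, and it underlies the approach of Dodziuk and
Patodi \cite{DP} to the conjecture of Ray and Singer \cite{RS}.
Dodziuk and Patodi proved that the zeta functions of the combinatorial
Laplacians converge to that of the Hodge Laplacian for $\re s>n/2$. At
$s=0$, where the determinant is defined, they diverge.

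\vskip 2mm

Here we determine the divergence at every $s\in\C$, on every closed
manifold and in every form degree.

Let $K$ be a smooth triangulation of $M$ with ordered vertices. Let
$K_N$ be its edgewise subdivision, in which each edge is cut into $N$
equal parts. Let $g$ be a Riemannian metric. More generally, $g$ need
only be smooth on each closed $n$-simplex of $K$, so piecewise flat
metrics are allowed. Let $E$ be a flat unitary bundle. We write
$\Delta$ for the Hodge Laplacian on $E$-valued $p$-forms, and
$\Delta_N$ for the Laplacian on $p$-cochains of $K_N$ with the $L^2$
inner product of Whitney forms. Let $\z(s)$ and $\z_N(s)$ be the sums
of $\lambda^{-s}$ over their non-zero eigenvalues. A quantity is
called \emph{local} if it is $\rank E$ times a sum of integrals, over
the simplices of $K$, of densities determined by finite jets of $g$
(Definition \ref{d:local}).

\vskip 3mm

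\noi{\bf Theorem} \ {\it The function $\z(s)$ is meromorphic on $\C$,
with at most simple poles at the points $(n-j)/2$, $j\geq0$. For each
$s_0\in\C$ there is $\e>0$ such that, uniformly for $s$ near $s_0$,
\begin{equation}\label{e:main}
\z_N(s)\ =\ \z(s)\ +\sum_{0\leq j\leq n-2\re s_0}c_j(s)\,N^{n-j-2s}
\ +\ O(N^{-\e}).
\end{equation}
The coefficient $c_j(s)$ is local. It is holomorphic except for a
possible simple pole at $(n-j)/2$, which cancels that of $\z(s)$.}

\vskip 3mm

Write $\fp_{N\to\infty}$ for the constant term of an expansion in the
functions $N^a\log^bN$. If $n-2s_0$ is not a non-negative integer,
\eqref{e:main} gives
\begin{equation}\label{e:nonres}
\fp_{N\to\infty}\ \z_N^{(l)}(s_0)=\z^{(l)}(s_0),\qquad l\geq0 .
\end{equation}
So analytic continuation and the lattice cut-off agree exactly at
these points. If $n-2s_0=j$ is a non-negative integer, then
\begin{equation}\label{e:res}
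\fp_{N\to\infty}\ \z_N^{(l)}(s_0)=(\z+c_j)^{(l)}(s_0),
\end{equation}
and each Laurent coefficient acquires a local defect. These are the
lattice counterparts of the formulae of \cite{PS}. The counterpart of
\eqref{e:PS} is the following (Theorem \ref{t:det}). As usual, zero
eigenvalues are omitted from determinants.

\vskip 3mm

\noi{\bf Theorem} \ {\it The function $\z(s)$ is regular at $0$, and
there are local quantities $L_0,\dots,L_n$ and $\e>0$ such that
\begin{equation}\label{e:det}
\log{\det}'(N^{-2}\Delta_N)=\sum_{j=0}^nL_j\,N^{n-j}
-2\z(0)\log N+\log{\det}_\z\Delta+O(N^{-\e}).
\end{equation}}

\vskip 2mm

For $p=0$ the finite determinant counts spanning trees. Let $M$ be
connected, and let $\Tt_N$ be the sum over the spanning trees of $K_N$
of the products of the finite element conductances. On surfaces these
are the cotangent weights. Then (Theorem \ref{t:trees})
\begin{equation}\label{e:trees}
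\log\Tt_N=\sum_{j=0}^nL'_j\,N^{n-j}-(2\z(0)+n)\log N
+\log\frac{\det_\z\Delta}{\vol(M)}+O(N^{-\e})
\end{equation}
with local $L'_j$. The results extend to manifolds with boundary
(Theorem \ref{t:bdry}). The proof also shows that the heat trace of an
arbitrary piecewise smooth metric has a complete expansion without
logarithms (Corollary \ref{c:heat}). For such expansions on piecewise
flat spaces and on curvilinear polygons see \cite{Ch,NRS}.

\vskip 2mm

Expansions of the form \eqref{e:det} have been studied mainly for
flat geometries. Duplantier and David \cite{DD} treated rectangles,
Kenyon \cite{Ke} simply connected rectilinear domains, and Chinta,
Jorgenson and Karlsson \cite{CJK} flat tori of any dimension. For tori
the finite-part point of view is due to Vertman \cite{Ve}, and
\eqref{e:main} was studied by Friedli and Karlsson \cite{FK}. Flat
surfaces with conical points and corners were treated by Finski
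\cite{Fi} and by Izyurov and Khristoforov \cite{IK}; see also
\cite{Gr}. Variable coefficients were considered in dimension one by
Forman \cite{Fo}, and on rectangles in $\Z^2$ by Sridhar \cite{Sr}. On
a general manifold, M\"uller's proof of the Ray--Singer conjecture
\cite{Mu} compares two flat bundles of equal rank, for which all the
terms $L_j$ cancel. We know of no earlier version of \eqref{e:main} or
\eqref{e:det} for a general curved closed manifold of dimension at
least two. Several of the works just cited evaluate their local
constants in closed form. We obtain the local terms only as convergent
integrals, and we do not optimize $\e$.

\vskip 2mm

The difficulty is that $K_N$ is not a lattice. Different lattices meet
along all the faces of $K$, and an error of relative size $N^{-n}$
would destroy the constant term. As in \cite{CJK,IK}, we split a heat
integral at an intermediate time. We do not, however, expand the
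discretization error. For short times we freeze the metric and expand
to all orders, allowing a fixed polynomial loss in $N$. For longer
times we use only a small power rate of convergence. Both estimates
hold in a common range, and this forces the coefficients of the first
to behave correctly at infinity (Proposition \ref{p:match}). No
regularity theory along the faces of $K$ is needed beyond that rate.

\section{Finite parts of lattice traces}

\subsection{Subdivisions, Whitney forms and local quantities}

Let $V$ be the ordered vertex set of $K$. Using barycentric
coordinates, we realize $M$ inside
$\Af=\{x\in\R^V:\sum x_v=1\}$, and we identify a simplex with its set
of vertices. Put $|x|=\max|x_v|$ and $\supp x=\{v:x_v\neq0\}$. The
edgewise subdivision $K_N$ \cite{EG} is cut out by the hyperplanes
\begin{equation}\label{e:hyp}
N\sum_{a\leq v\leq b}x_v\in\Z,\qquad a,b\in V.
\end{equation}
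Its vertices are the points $m/N$ with $m\in\N^V$, $\sum m_v=N$ and
$\supp m\in K$. After dilation by $N$, its simplices are lattice
translates of finitely many. On each simplex of $K$, $dy$ is Lebesgue
measure normalized by the lattice $\Z^V$.

A \emph{piecewise smooth metric} $g$ consists of a Riemannian metric
$g_S$, smooth up to the boundary, on each $n$-simplex $S$ of $K$. No
matching condition is imposed. We give $d$ its maximal domain in the
$L^2$ forms on $M$ with values in $E$, and take adjoints with respect
to $g$. The Whitney forms of $K_N$ \cite{Wh,DP} make up a subcomplex
$\Ww_N^\bullet$, isomorphic to the simplicial cochain complex. We
denote its differential by $d_N$.

Fix $0\leq p<n$, and set
$$A=d^*d\ \text{ on $p$-forms},\qquad A_N=d_N^*d_N\ \text{ on }\Ww_N^p.$$
The non-zero spectrum of a Hodge Laplacian, discrete or not, is the
union of the non-zero spectra of these operators in two consecutive
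degrees. It therefore suffices to prove \eqref{e:main} and
\eqref{e:det} for $A$ and $A_N$. \emph{From now on $\z$ and $\z_N$
denote their zeta functions.}

\begin{defn}\label{d:local}
A function $\kappa_\sigma$ on a closed simplex $\sigma$ of $K$ is a
local density if it is smooth, and if $\kappa_\sigma(y)/\rank E$ is
determined by the ordered star of $\sigma$, the point $y$, and a
finite jet at $y$ of the metrics $g_S$ with $S\supset\sigma$. A
quantity is local if it equals
$\sum_{\sigma\in K}\int_\sigma\kappa_\sigma\,dy$ with local densities
$\kappa_\sigma$.
\end{defn}

Fix an integer $k\geq1$ and put $\phi(\lambda)=\lambda^ke^{-\lambda}$.
Extend $\phi(tA_N)$ by zero on the orthogonal complement of
$\Ww_N^p$. For a function $\chi$ on $\Af$ with bounded derivatives,
acting by multiplication, set
$$\Theta_N(t;\chi)=\tr\big(\chi\,\phi(tA_N)\big),\qquad
\Theta(t;\chi)=\tr\big(\chi\,\phi(tA)\big).$$
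Then
\begin{equation}\label{e:mellin}
\Gamma(s+k)\,\z_N(s)=\int_0^\infty t^{s-1}\Theta_N(t;1)\,dt,
\qquad\re s>-k.
\end{equation}
The function $\chi$ serves only to prove locality. We write
$\|\chi\|$ for a $C^l$ norm, where $l$ depends only on the orders of
expansion and differentiation involved. For $\sigma\in K$, we write
$\dd_\sigma^\nu$ for monomials in the transversal vector fields
$\dd_v-\dd_{\min\sigma}$, $v\notin\sigma$.

\subsection{The expansion at the scale of the mesh}

We first describe how $K_N$ looks from one of its vertices. For
$m\in\N^V$ with $\supp m\in K$, put
$$X_m=\Big\{x\in\R^V:\ \sum x_v=0,\ \ m+x\geq0,\ \
\supp(m+x)\in K\Big\},$$
triangulated by the hyperplanes \eqref{e:hyp} with $N=1$. This is a
finite complex, and the origin is one of its vertices. It depends
locally on $m$:
\begin{equation}\label{e:agree}
\begin{gathered}
\text{if }\min(m_v,\ell)=\min(m'_v,\ell)\text{ for all }v,\\
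\text{then $X_m$ and $X_{m'}$ coincide in }|x|<\ell .
\end{gathered}
\end{equation}
Each $n$-simplex of $X_m$ is parallel to the simplex
$S=\supp(m+x)$ of $K$, where $x$ is any of its interior points.

Extend the coefficients of each $g_S$ to $\Af$, keeping them uniformly
positive and with bounded derivatives. For $y\in\Af$ and $h\in\R$, give
the $n$-simplices of $X_m$ parallel to $S$ the metric $g_S(y+hx)$. We
call the result a \emph{model}. The parameters $m,y,h$ are
independent. When $\sum m_v=N$, $y=m/N$ and $h=1/N$, the model is
$K_N$ with the metric $N^2g$.

On a model, let $\sM$ and $\sM'$ be the Gram matrices of the
elementary Whitney forms of degrees $p$ and $p+1$. Let $\sM_f$ be the
Gram matrix in degree $p$ with a weight function $f$. We use the
$\ell^2$ norm on cochains. The matrices $d$, $\sM$, $\sM'$ have bounded
range, and $c\leq\sM,\sM'\leq C$, uniformly over all models. The
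entries of $\dd_y^\beta\dd_h^l\sM$ and $\dd_y^\beta\dd_h^l\sM'$ near a
point $x$ are $O((1+|x|)^l)$. Set
$$\sB(z)=d^t\sM'd+z\sM .$$
Choose $\Lambda\geq2$ with $d^t\sM'd\leq\frac12\Lambda\sM$ on all
models, and let
$$\Omega=\{0<|z|\leq\Lambda,\ |\arg z|\leq3\pi/4\}\cup\{|z|=\Lambda\}.$$

\begin{lem}\label{l:resolvent}
Let $R\geq1$, and let $z\in\Omega$ with $|z|\geq R^{-2}$. Let
$\sms,\sms'$ be $p$-simplices in the closed star of the origin. Then,
uniformly in $m,y,h,z,R$,
\begin{equation}\label{e:entry}
\big|\dd_y^\beta\dd_h^l\,(\sB^{-1})_{\sms\sms'}\big|\leq C\,R^{4+l}.
\end{equation}
If two models coincide in $|x|<\ell$, together with their metrics, for
all $y$ and $h$, then the corresponding derivatives differ by at most
$C\,R^{4+l}e^{-c\ell/R}$.
\end{lem}

\begin{proof}
We use the method of Combes and Thomas \cite{CT}, in the energy norm
$$\|u\|_z^2=\|du\|^2+|z|\,\|u\|^2 .$$
Let $\Hh$ be the space of cochains with this norm, and $\Hh'$ its
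dual. For $z\in\Omega$ one has
$|\langle\sB u,u\rangle|\geq c\|u\|_z^2$.

Let $w_\eta$ be the diagonal matrix with entries $e^{\eta|x_\sms|}$,
where $x_\sms$ is the barycentre of $\sms$. For $|\eta|\leq1$,
conjugation by $w_\eta$ changes each of $d,d^t,\sM,\sM'$ by
$O(|\eta|)$ in norm. Since $|z|^{-1/2}\leq R$, it changes
$\sB:\Hh\to\Hh'$ by $O(R|\eta|)$ when $R|\eta|\leq1$. Hence, with
$\eta_0=c_0/R$ and $c_0$ small,
\begin{equation}\label{e:CT}
\|w_\eta\sB^{-1}w_\eta^{-1}\|_{\Hh'\to\Hh}\leq C,
\qquad|\eta|\leq\eta_0 .
\end{equation}
For such $\eta$ we also have
$\|w_\eta d\,w_\eta^{-1}u\|\leq C\|u\|_z$. Moreover
$(1+|x|)^le^{-\eta'|x|}\leq C\eta'^{-l}$ for $0<\eta'\leq1$. So for
$0<\eta'\leq\eta\leq\eta_0$,
\begin{equation}\label{e:dB}
\|w_{\eta-\eta'}\,(\dd_y^\beta\dd_h^l\sB)\,w_\eta^{-1}\|_{\Hh\to\Hh'}
\leq C\,\eta'^{-l}.
\end{equation}
When $l=0$ this also holds with $\eta'=0$.

A derivative of $\sB^{-1}$ is a sum of alternating products of
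$\sB^{-1}$ and derivatives of $\sB$. Apply such a product to the basis
vector $e_{\sms'}$. Start with the weight $\eta_0$, and lower it by
$\eta_0/l$ for each $h$-derivative. The basis vectors near the origin
have weighted $\Hh'$ norm $O(|z|^{-1/2})$. So \eqref{e:CT} and
\eqref{e:dB} bound the entry by $CR^l/|z|$, which proves
\eqref{e:entry}.

For the comparison we may assume that $\ell$ exceeds a fixed constant.
Let $\sB_1,\sB_2$ be the two matrices, and put
$u=\sB_1^{-1}e_{\sms'}$. By \eqref{e:CT},
$\|w_{\eta_0}u\|\leq CR^2$. Let $\tilde u$ be the restriction of $u$
to $|x|\leq\ell-C_1$, with $C_1$ a fixed multiple of the range of
$\sB$. Then $\tilde u$ is a cochain on both models, and
$$\|\sB_2\tilde u-e_{\sms'}\|\leq CR^2e^{-\eta_0\ell}.$$
As $\|\sB_2^{-1}\|\leq CR^2$ on $\ell^2$, the two entries differ by at
most $CR^4e^{-\eta_0\ell}$. For the derivatives of the difference $f$,
combine this with \eqref{e:entry} by the inequality
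$\|f\|_{C^i}\leq C\|f\|_{C^0}^{1/2}\|f\|_{C^{2i}}^{1/2}$ in the
variables $(y,Rh)$.
\end{proof}

What matters in \eqref{e:entry} is that a derivative in $h$ costs one
power of $R$ and a derivative in $y$ costs none. The fixed loss $R^4$
is harmless.

We also need the Euler--Maclaurin formula on a simplex $\sigma$ of
dimension $n'$ \cite{GS,Ta}. For $f\in C^\infty(\sigma)$ and
$J\geq1$,
\begin{equation}\label{e:EM}
\sum_{y\in\sigma^\circ\cap N^{-1}\Z^V}f(y)
=\sum_{i<J}N^{n'-i}\,\Ee_i(f)+O(N^{n'-J}\|f\|).
\end{equation}
Here $\Ee_i(f)$ is a sum of integrals, over the faces of $\sigma$, of
universal differential operators of order at most $i$ applied to $f$.
The formula follows from the one-dimensional case by a partition of
unity, because $\sigma$ is an orthant near each vertex.

\begin{prop}\label{p:mesh}
For $\tau>0$ put $R=1+\sqrt\tau$ and $\varpi=\min(1,\tau)^k$. There
are distributions
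\begin{equation}\label{e:bj}
b_j(\tau;\chi)=\sum_{\sigma\in K}\sum_{|\nu|\leq j}\int_\sigma
b_{j,\sigma,\nu}(\tau,y)\,\dd_\sigma^\nu\chi(y)\,dy,\qquad j\geq0,
\end{equation}
such that, for all $J\geq1$ and $0<t\leq1$, with $\tau=N^2t$,
\begin{equation}\label{e:mesh}
\Big|\Theta_N(t;\chi)-\sum_{j<J}N^{n-j}\,b_j(\tau;\chi)\Big|
\leq C_J\,\varpi\,N^{n+4}\Big(\frac RN\Big)^J\|\chi\| .
\end{equation}
The $b_{j,\sigma,\nu}$ are local densities which involve only the
$j$-jet of $g$ and depend continuously on $\tau$. They satisfy
\begin{equation}\label{e:bjbound}
|\dd_y^\beta b_{j,\sigma,\nu}(\tau,y)|\leq
C_{j,\beta}\,\varpi\,R^{4+j}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a sum over vertices.} Let $\mathcal C$ be the
positively oriented boundary of
$$\{|z|<R^{-2}\}\cup\{|z|<\Lambda,\ |\arg z|>3\pi/4\}.$$
It lies in $\Omega$, it encloses $[-\Lambda/2,0]$, and
$|\phi(-\tau z)|\leq C\varpi$ on it. On a model, let $\psi$ be the
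piecewise linear hat function of the origin, and let
$f(x)=\psi(x)\chi(y+hx)$. Set
$$F_m(y,h)=\frac1{2\pi i}\int_{\mathcal C}\phi(-\tau z)\,
\tr\big(\sB(z)^{-1}\sM_f\big)\,dz .$$

On $K_N$, the operator $(N^{-2}A_N+z)^{-1}$ has matrix $\sB^{-1}\sM$,
and the compression of multiplication by $f$ has matrix
$\sM^{-1}\sM_f$. The hat functions sum to $1$. So for the trivial line
bundle
\begin{equation}\label{e:vertexsum}
\Theta_N(t;\chi)=\sum_mF_m(m/N,1/N),
\end{equation}
where $m/N$ runs over the vertices of $K_N$.

For general $E$, note that some $m_v$ is at least $N/(n+1)$. The
region $|x|<N/(n+1)$ then lies in the open star of $v$, over which $E$
is trivial. The comparison argument of Lemma \ref{l:resolvent} shows
that $\Theta_N$ is $\rank E$ times the sum in \eqref{e:vertexsum}, up
to
\begin{equation}\label{e:negl}
O\big(\varpi N^nR^4e^{-cN/R}\|\chi\|\big).
\end{equation}
Since $R\leq2N$, such errors are admissible in \eqref{e:mesh}. We may
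thus take $E$ trivial.

\vskip 1mm

\emph{Step 2: separating the faces.} By \eqref{e:agree} and Lemma
\ref{l:resolvent}, $F_m$ converges with all derivatives when some of
the $m_v$ tend to infinity. We use this to define $F_m$ for $m$ with
infinite entries.

Fix $\rho\in K$, and consider those $m$ with $\supp m=\rho$. For
$I\subset\rho$, let $m(I)$ be obtained from $m$ by setting
$m_v=\infty$ for $v\in\rho\setminus I$. Put
$$F_m^I=\sum_{I'\subset I}(-1)^{|I\setminus I'|}F_{m(I')},
\qquad\text{so that}\qquad F_m=\sum_{I\subset\rho}F_m^I .$$
The function $F^I_m$ depends on $m$ only through
$m_I=(m_v)_{v\in I}$. For each $v\in I$ it is a sum of differences
between models which agree in $|x|<m_v$. Take the largest such $m_v$,
and write $\mu=\sum_{v\in I}m_v$. Lemma \ref{l:resolvent} gives
\begin{equation}\label{e:FI}
|\dd_y^\beta\dd_h^lF_m^I|\leq C\,\varpi\,R^{4+l}e^{-c\mu/R}\|\chi\| .
\end{equation}
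Hence the terms of \eqref{e:vertexsum} with $\mu>N/2$ contribute
\eqref{e:negl}. These include all terms with $I=\rho$.

\vskip 1mm

\emph{Step 3: summation.} Let $I\neq\rho$, $\sigma=\rho\setminus I$
and $n'=\dim\sigma$, so that $n'+|I|\leq n$. Fix $m_I$ with
$\mu\leq N/2$, and put $h=1/N$. As the remaining entries of $m$ vary,
$$m/N=(1-h\mu)\,y+h\,m_I,\qquad
y\in\sigma^\circ\cap(N-\mu)^{-1}\Z^V .$$
By \eqref{e:EM}, with $N-\mu$ in place of $N$, the sum of
$F_m^I(m/N,h)$ over these entries is
$$N^{n'}\Phi_{m_I}(h)
+O\big(\varpi R^4N^{n'-J}e^{-c\mu/R}\|\chi\|\big),$$
where
$$\Phi_{m_I}(h)=\sum_{i<J}h^i(1-h\mu)^{n'-i}\,
\Ee_i\Big(y\mapsto F_m^I\big((1-h\mu)y+hm_I,\,h\big)\Big).$$
For $0\leq h\leq1$ with $h\mu\leq\frac12$, \eqref{e:FI} gives
$$|\Phi_{m_I}^{(l)}(h)|\leq
C\,\varpi\,R^4(R+\mu)^l\,e^{-c\mu/R}\|\chi\| .$$
Expand $\Phi_{m_I}$ to order $J$ at $h=0$, and sum over $m_I$ using
$$\sum_{m_I}(R+\mu)^le^{-c\mu/R}\leq CR^{l+|I|}.$$
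The remainders total at most $C\varpi R^4N^n(R/N)^J\|\chi\|$. In the
Taylor coefficients, extending the sum to all $m_I$ costs another
error \eqref{e:negl}.

The coefficient of $h^l$ contributes to $b_j$ with $j=n-n'+l$. It is
bounded by
$$C\varpi R^{4+l+|I|}\|\chi\|\leq C\varpi R^{4+j}\|\chi\| .$$
The terms with $j\geq J$ can therefore be absorbed into the remainder.
This proves \eqref{e:mesh}.

\vskip 1mm

\emph{Step 4: the form of the coefficients.} Each contribution to
$b_j$ is an integral over a face of $\sigma$, and involves at most $j$
derivatives of $g$ and $\chi$ in total. Its coefficients obey
\eqref{e:bjbound}, because derivatives in $y$ cost nothing in
\eqref{e:FI}.

By Lemma \ref{l:resolvent}, only the metrics $g_S$ with
$S\supset\sigma$ survive when $m_v\to\infty$ for $v\in\sigma$. They
are evaluated at the points $(1-h\mu)y+h(m_I+x)$, which lie in the
affine span of $S$. At $h=0$ the derivatives therefore involve only
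the jets of these $g_S$ at $y$, and not the chosen extensions.

Finally, integrate by parts all derivatives of $\chi$ tangent to a
face, working downwards in the dimension of the face. This yields the
form \eqref{e:bj} and preserves the properties just listed.
\end{proof}

\subsection{Convergence at the scale of the manifold}

Fix a smooth metric $g_0$ on $M$, and let $H^\alpha$ be the usual
Sobolev spaces of $E$-valued forms. Here norms without a subscript are
$L^2$ norms. We use a smoothed version of the de Rham map, in the
spirit of \cite{Chr,CW}. The proof is in Appendix B.

\begin{lem}\label{l:interp}
For large $N$ there are maps $\Pi_N:L^2\to\Ww_N^\bullet$ of degree $0$
and $H_N:\Ww_N^\bullet\to\Ww_N^\bullet$ of degree $-1$ such that:
\begin{enumerate}
\item $d\,\Pi_N=\Pi_Nd$ on the domain of $d$;
\item $\|u-\Pi_Nu\|\leq CN^{-\alpha}\|u\|_{H^\alpha}$ for
$0\leq\alpha\leq1$;
\item $u-\Pi_Nu=dH_Nu+H_Ndu$ and $\|H_Nu\|\leq CN^{-1}\|u\|$ for
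$u\in\Ww_N^\bullet$.
\end{enumerate}
\end{lem}

Let $P$ be the $g$-orthogonal projection onto the closed $p$-forms.
Let $Q$ and $Q_N$ be those onto the exact $(p+1)$-forms and onto
$d\Ww_N^p$. Define $T\eta$ as the form of least norm with
$dT\eta=Q\eta$. Define $T_N\eta$ as the Whitney form of least norm
with $dT_N\eta=Q_N\eta$. Then $G=TT^*$ and $G_N=T_NT_N^*$ invert $A$
and $A_N$ on their ranges, and vanish on the orthogonal complements.

\begin{prop}\label{p:norm}
There is $\alpha\in(0,\frac14]$ such that
$\|T-T_N\|\leq CN^{-\alpha}$.
\end{prop}

\begin{proof}
We first show that $T$ and $T^*$ gain a little regularity. The
perturbation argument is familiar from Maxwell's equations
\cite{BGL}.

Write $\langle u,v\rangle_g=\langle\Gg u,v\rangle_{g_0}$. The
endomorphisms $\Gg^{\pm1}$ are piecewise smooth. They are bounded on
$H^{1/4}$, because the characteristic function of a Lipschitz domain
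is a multiplier there \cite{St}. Let $P_0$ and $T_0$ be the operators
$P$ and $T$ for $g_0$. They are pseudodifferential, of orders $0$ and
$-1$.

Choose $c>0$ with $\|1-c\Gg\|<1$ on $L^2(g_0)$. The form $Pu$ is the
closed solution $w$ of $P_0\Gg(u-w)=0$. So
$$P=\sum_{i\geq0}\big(P_0(1-c\Gg)\big)^i\,cP_0\Gg .$$
The operator $P_0(1-c\Gg)$ has norm less than $1$ on $L^2$ and is
bounded on $H^{1/4}$. By interpolation it has norm less than $1$ on
$H^\alpha$ for small $\alpha>0$. Thus $P$ is bounded on $H^\alpha$,
and likewise $Q$. Now
$$T=(1-P)\,T_0\,Q,\qquad T^*=Q\,\Gg^{-1}T_0^\dagger\Gg\,(1-P),$$
where $\dagger$ is the adjoint for $g_0$. Both therefore map $L^2$
boundedly to $H^\alpha$.

Let $\eta\in d\Ww_N^p$ and $\omega=T\eta$. By Lemma \ref{l:interp},
the Whitney form $\omega'=\Pi_N\omega+H_N\eta$ satisfies
$$d\omega'=\eta,\qquad\|\omega'-\omega\|\leq CN^{-\alpha}\|\eta\| .$$
Every primitive $\omega''$ of $\eta$ has
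$\|\omega''\|^2=\|\omega\|^2+\|\omega''-\omega\|^2$. So $T_N\eta$ is
the Whitney primitive nearest to $\omega$, and
$\|(T-T_N)Q_N\|\leq CN^{-\alpha}$.

On the other hand, $T^*$ takes values in the exact forms, which
$\Pi_N$ maps into $d\Ww_N^p$. Hence
$$\|T(1-Q_N)\|=\|(1-Q_N)T^*\|\leq C\|(1-\Pi_N)T^*\|\leq CN^{-\alpha}.$$
Since $T_N=T_NQ_N$, this completes the proof.
\end{proof}

\begin{prop}\label{p:conv}
For every sufficiently large even integer $q$, and all $t>0$,
\begin{gather}
|\Theta_N(t;\chi)-\Theta(t;\chi)|\leq
CN^{-\alpha}\,t^{-q}\sup|\chi|,\label{e:conv}\\
|\Theta(t;\chi)|+|t\dd_t\Theta(t;\chi)|\leq C\,t^{-q}\sup|\chi| .
\label{e:crude}
\end{gather}
\end{prop}

\begin{proof}
The singular values of $T$ are $O(j^{-1/n})$, like those of $T_0$.
This gives \eqref{e:crude}. Those of $T_N$ differ from them by
$O(N^{-\alpha})$ and vanish for $j>CN^n$. They are therefore
$O(j^{-\alpha/n})$, uniformly in $N$.

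So $G$ and $G_N$ are uniformly bounded in some Schatten class. For
large $r$, H\"older's inequality and Proposition \ref{p:norm} give, in
Hilbert--Schmidt norm,
$$\|G^r\|_2+\|G_N^r\|_2\leq C,\qquad
\|G^r-G_N^r\|_2\leq CN^{-\alpha}.$$
The function $w(x)=\phi(x^{-1/r})^{1/2}$, with $w(0)=0$, is Lipschitz
on $[0,\infty)$. It is therefore Lipschitz on non-negative operators
for the Hilbert--Schmidt norm. We have $\phi(tA)=w(t^{-r}G^r)^2$, and
similarly for $A_N$. The trace norm of $\phi(tA_N)-\phi(tA)$ is thus
at most $CN^{-\alpha}t^{-2r}$. Take $q=2r$.
\end{proof}

\subsection{A Laurent expansion for lattice zeta functions}

The bound \eqref{e:bjbound} is far too weak for large $\tau$. We now
improve it by comparing Propositions \ref{p:mesh} and \ref{p:conv}.
Put
$$\tilde b_j(\tau;\chi)=\tau^{(n-j)/2}\,b_j(\tau;\chi),
\qquad\theta=\alpha/4 .$$

\begin{prop}\label{p:match}
There are distributions $a_j$ such that, for every $j\geq0$,
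\begin{equation}\label{e:limit}
\tilde b_j(\tau;\chi)=a_j(\chi)+O(\tau^{-\theta/2}\|\chi\|),
\qquad\tau\to\infty,
\end{equation}
and
\begin{equation}\label{e:cont}
\Theta(t;\chi)\sim\sum_{j\geq0}a_j(\chi)\,t^{(j-n)/2},\qquad t\to0 .
\end{equation}
\end{prop}

\begin{proof}
All the bounds below carry a factor $\|\chi\|$, which we suppress. Fix
$q$ as in Proposition \ref{p:conv}, and let $0<\delta\leq\theta/(2q)$.
Take $J$ so large that
$$(n+4)(\tfrac12+\delta)-\delta J\leq-\theta .$$
For large $\tau$, consider the interval
$I_\tau=[\frac12\tau^{-\delta},2\tau^{-\delta}]$ and the functions
$$f(u)=u^n\,\Theta(u^2;\chi),\qquad
P_\tau(u)=\sum_{j<J}\tilde b_j(\tau;\chi)\,u^j .$$
We claim that
\begin{equation}\label{e:poly}
|f(u)-P_\tau(u)|\leq C\tau^{-\theta},\qquad u\in I_\tau .
\end{equation}

Suppose first that $u=\sqrt\tau/N\in I_\tau$ with $N$ an integer, and
put $t=u^2$. Then $N$ is comparable to $\tau^{1/2+\delta}$, and
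$R/N\leq2u$. By the choice of $J$, the error in \eqref{e:mesh} is
$O(\tau^{-\theta})$. The error in \eqref{e:conv} is
$O(\tau^{-\alpha/2+2q\delta})$, which is also $O(\tau^{-\theta})$.
Since $N^{n-j}b_j=u^{j-n}\tilde b_j$, the claim holds at these points.

Their spacing is $O(u\tau^{-1/2})$. By \eqref{e:crude},
$|f|+|uf'|\leq C\tau^\theta$ on $I_\tau$. Lagrange interpolation at
$J$ well separated points of the above kind then gives
$|uP_\tau'|\leq C\tau^\theta$ on $I_\tau$. Passing to the nearest such
point therefore changes $f-P_\tau$ by $O(\tau^{\theta-1/2})$. As
$\theta\leq\frac14$, this proves \eqref{e:poly}.

Now let $\tau\leq\tau'\leq2\tau$. Both $I_\tau$ and $I_{\tau'}$
contain $[\frac12\tau^{-\delta},\tau^{-\delta}]$, and $f$ does not
depend on $\tau$. So the polynomial $P_\tau-P_{\tau'}$ is
$O(\tau^{-\theta})$ on that interval. Hence
\begin{equation}\label{e:cauchy}
|\tilde b_j(\tau;\chi)-\tilde b_j(\tau';\chi)|
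\leq C\tau^{-\theta+j\delta},\qquad j<J .
\end{equation}
The function $\tilde b_j$ does not depend on $\delta$ or $J$. Given
$j$, we may thus choose $\delta$ with $j\delta\leq\theta/2$, and
$J>j$. Summing over dyadic intervals gives \eqref{e:limit}.

Finally, insert \eqref{e:limit} in \eqref{e:poly} with
$u=\tau^{-\delta}$. This gives
$f(u)=\sum_{j<J}a_j(\chi)u^j+O(u^{\theta/(2\delta)})$. As $\delta$ is
arbitrarily small, \eqref{e:cont} follows.
\end{proof}

The convergence in \eqref{e:limit} holds for each density separately.
This is proved in Appendix A.

\begin{lem}\label{l:density}
There are $\gamma\in(0,\theta/2]$ and local densities
$a_{j,\sigma,\nu}$ such that, as $\tau\to\infty$,
$$\tau^{(n-j)/2}\,b_{j,\sigma,\nu}(\tau,\cdot)
=a_{j,\sigma,\nu}+O(\tau^{-\gamma})\qquad\text{in }C^\infty(\sigma).$$
\end{lem}

From now on $\chi=1$, and we drop it from the notation. Put
$\omega_j=s+(j-n)/2$. For $\re s>-k$ and $\re\omega_j<\gamma$, define
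$c_j(s)$ by
\begin{equation}\label{e:cj}
\Gamma(s+k)\,c_j(s)=\int_0^1\tau^{s-1}b_j(\tau)\,d\tau
+\int_1^\infty\tau^{\omega_j-1}\big(\tilde b_j(\tau)-a_j\big)\,d\tau
-\frac{a_j}{\omega_j}.
\end{equation}
By \eqref{e:bjbound} and Lemma \ref{l:density}, the same formula can
be applied to each density $b_{j,\sigma,0}$. So $c_j(s)$ is local, and
so are all its Laurent coefficients.

\begin{thm}\label{t:main}
The function $\z(s)$ extends meromorphically to $\C$, with at most
simple poles at the points $(n-j)/2$. Let $s_0\in\C$ and
$k>1-\re s_0$. On a small disc $D$ centred at $s_0$, the function
$$\z_N(s)-\z(s)-\sum_{0\leq j\leq n-2\re s_0}c_j(s)\,N^{n-j-2s}$$
is holomorphic, and it is $O(N^{-\e})$ uniformly, for some $\e>0$.
\end{thm}

\begin{proof}
The formula \eqref{e:mellin} holds for $\z$ and $\Theta$ when $\re s$
is large. So \eqref{e:cont} gives the continuation to $\re s>-k$, and
$k$ is arbitrary. The residue of $\Gamma(s+k)\z(s)$ at $\omega_j=0$ is
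$a_j$. By \eqref{e:cj} the poles therefore cancel.

Call $j$ \emph{low} if $j\leq n-2\re s_0$, and \emph{high} otherwise.
Choose $D$ so small that the following hold.
\begin{itemize}
\item On $\overline D$, $\re s>-k$, and $\re\omega_j<\gamma$ for low
$j$.
\item On $\overline D$, $\re\omega_j\geq\e_1$ for high $j$, where
$0<\e_1\leq\frac12$.
\item No $\omega_j$ vanishes on $\dd D$.
\end{itemize}
By the maximum principle it is enough to prove the estimate on
$\dd D$.

Split the integral \eqref{e:mellin} at $t_0=N^{-\delta}$, where
$\delta>0$ is small. For $t\geq t_0$ use \eqref{e:conv}, with
$q>\re s$ on $\overline D$. Replacing $\Theta_N$ by $\Theta$ costs
$O(N^{-\alpha}t_0^{-q-k})$. This is $O(N^{-\alpha/2})$ if $\delta$ is
small enough.

For $t\leq t_0$ we have $R/N\leq2N^{-\delta/2}$, and
$\int_0^{t_0}t^{\re s-1}\varpi\,dt\leq CN^{2k}$. Having fixed
$\delta$, we can therefore choose $J$ so that the remainder in
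\eqref{e:mesh} contributes $O(N^{-1})$. With $X=N^2t_0$ we obtain
\begin{equation}\label{e:split}
\begin{split}
\Gamma(s+k)\,\z_N(s)={}&\int_{t_0}^\infty t^{s-1}\Theta(t)\,dt\\
&+\sum_{j<J}N^{-2\omega_j}\int_0^X\tau^{s-1}b_j(\tau)\,d\tau
+O(N^{-\alpha/2}).
\end{split}
\end{equation}

For high $j$, the function $\tilde b_j$ is bounded at infinity. The
$j$-th term of the sum is then $O(N^{-2\e_1}+t_0^{\e_1})$. For low
$j$, \eqref{e:limit} and \eqref{e:cj} show that it equals
$$\Gamma(s+k)\,c_j(s)\,N^{-2\omega_j}
+a_j\frac{t_0^{\omega_j}}{\omega_j}
+O\big(t_0^{\re\omega_j}X^{-\gamma}\big).$$
The last error is $O(N^{-\gamma})$ for small $\delta$. On the other
hand, \eqref{e:cont} gives
$$\Gamma(s+k)\,\z(s)=\int_{t_0}^\infty t^{s-1}\Theta(t)\,dt
+\sum_{j\text{ low}}a_j\frac{t_0^{\omega_j}}{\omega_j}
+O(t_0^{\e_1}).$$
Subtracting this from \eqref{e:split} proves the theorem.
\end{proof}

Cauchy's formula allows the expansion to be differentiated in $s$. If
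$n-2s_0$ is not a non-negative integer, no power $N^{n-j-2s_0}$ is
constant, and we get \eqref{e:nonres}. If $n-2s_0=j$, write
$$\z(s)+c_j(s)N^{-2(s-s_0)}
=(\z+c_j)(s)+c_j(s)\big(e^{-2(s-s_0)\log N}-1\big).$$
The Taylor coefficients of the last term are polynomials in $\log N$
without constant term. This gives \eqref{e:res}.

\begin{rk}{\rm
Only the interiors of the $n$-simplices contribute to $b_0$. Let
$\mathsf a_S(y,\xi)$ be the Fourier symbol of the periodic operator
$\sM^{-1}d^t\sM'd$ on the lattice of $S$, with the metric frozen at
$y$. Then, for $\re s<n/2$,
$$c_0(s)=\rank E\ \sum_S\int_Sdy\int\tr\,\mathsf a_S(y,\xi)^{-s}\,d\xi .$$
Here $d\xi$ is the probability measure on the dual torus, and zero
eigenvalues are omitted. The dual torus thus plays the role of the
cut-off ball in \cite{PS}.}
\end{rk}

\section{Application to Determinants and Spanning Trees}

\subsection{The zeta determinant}

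Theorem \ref{t:main} allows a pole at $s=0$. It is excluded because
the rank of a coboundary map is a combinatorial quantity.

\begin{thm}\label{t:det}
The functions $\z(s)$ and $c_n(s)$ are regular at $0$, and for some
$\e>0$
$$\log{\det}'(N^{-2}A_N)=-\sum_{j=0}^nc_j'(0)\,N^{n-j}
-2\z(0)\log N-\z'(0)+O(N^{-\e}).$$
Consequently \eqref{e:det} holds for the Hodge Laplacian in every
degree.
\end{thm}

\begin{proof}
Let $r_0$ be the residue of $\z$ at $0$. Evaluating Theorem
\ref{t:main} at $s=0$ gives
$$\z_N(0)=\sum_{j<n}c_j(0)\,N^{n-j}+2r_0\log N+{\rm const}+o(1).$$
But $\z_N(0)$ is the rank of $d_N$ in degree $p$, which equals
$$\sum_{i\leq p}(-1)^{p-i}\big(\dim\Ww_N^i-\dim H^i(M;E)\big).$$
The simplices of $K_N$ interior to a given face of $K$ fall into
finitely many translation classes. Each class is counted by a binomial
coefficient in $N$. So the rank is a polynomial in $N$ for large $N$,
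and $r_0=0$. Since the poles cancel, $c_n$ is regular at $0$ too.

The zeta function of $N^{-2}A_N$ is $N^{2s}\z_N(s)$. On a smaller disc
about $0$, and with a smaller $\e$,
$$N^{2s}\z_N(s)=N^{2s}\z(s)+\sum_{j=0}^nc_j(s)\,N^{n-j}+O(N^{-\e}).$$
Now differentiate at $0$. Adding the formulae in two consecutive
degrees gives \eqref{e:det}.
\end{proof}

\begin{cor}\label{c:heat}
For every piecewise smooth metric and every degree, $\tr\,e^{-t\Delta}$
has a complete asymptotic expansion as $t\to0$ in the powers
$t^{(j-n)/2}$, $j\geq0$, with no logarithmic terms.
\end{cor}

\begin{proof}
Take $k=1$. Then $\Theta(t)=-t\dd_t\sum e^{-t\lambda}$, where
$\lambda$ runs over the non-zero eigenvalues of $A$. Integrate
\eqref{e:cont}. A logarithm could come only from $a_n$, and
$a_n=r_0=0$.
\end{proof}

\subsection{Spanning trees}

Let $M$ be connected, $E$ the trivial line bundle, and $p=0$. Let
$\psi_a$ be the hat functions of $K_N$. Give the edge $ab$ the
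conductance
$$c_{ab}=-N^{n-2}\int_M\langle d\psi_a,d\psi_b\rangle\,d\vol_g ,$$
which may be of either sign. Let $\Tt_N$ be the sum, over the spanning
trees of the $1$-skeleton of $K_N$, of the products of the
conductances of their edges.

\begin{thm}\label{t:trees}
The expansion \eqref{e:trees} holds.
\end{thm}

\begin{proof}
For the metric $N^2g$, the matrix $\sS=d^t\sM'd$ is the Laplacian of
this weighted graph. By the matrix-tree theorem, all its cofactors
equal $\Tt_N$. The entries of $\sM$ sum to $N^n\vol(M)$. The
coefficient of $z$ in $\det(\sS+z\sM)$ therefore gives
\begin{equation}\label{e:kirchhoff}
\Tt_N\,N^n\,\vol(M)=\det\sM\cdot{\det}'(N^{-2}\Delta_N).
\end{equation}

It remains to expand $\log\det\sM$. Take a contour in the right
half-plane which surrounds the spectrum of $\sM$ for all models. Then
$$\log\det\sM=\frac1{2\pi i}\oint\frac{\log z}{z}\,
\tr\big((z-\sM)^{-1}\sM\big)\,dz .$$
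On the contour, $z-\sM$ has bounded range and uniformly bounded
inverse. So the proof of Lemma \ref{l:resolvent} applies to it with
$R=1$ and the $\ell^2$ norm. The proof of Proposition \ref{p:mesh}
then expands $\log\det\sM$ in the powers $N^{n-j}$, with local
coefficients. Combine this with \eqref{e:kirchhoff} and Theorem
\ref{t:det}.
\end{proof}

For a smooth metric on a surface, $\z(0)=\chi(M)/6-1$, and the
logarithmic term in \eqref{e:trees} is $-\frac13\chi(M)\log N$. For a
smooth metric in odd dimension it is $(2-n)\log N$.

\subsection{Manifolds with boundary}

Now let $M$ be compact with boundary. The absolute boundary condition
corresponds to all cochains. The relative one corresponds to the
cochains vanishing on $\dd M$. In Definition \ref{d:local}, the star
of a simplex is understood with its boundary simplices marked.

\begin{thm}\label{t:bdry}
Theorems \ref{t:main} and \ref{t:det} and Corollary \ref{c:heat} hold
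for both boundary conditions. Theorem \ref{t:trees} holds for the
absolute one.
\end{thm}

\begin{proof}
Section 1.2 uses only that $K$ is a finite complex of pure dimension
$n$. In the relative case we delete from each model the rows and
columns of the boundary simplices. This preserves \eqref{e:agree} and
all the matrix bounds.

For Section 1.3, pass to the double of $M$. The doubled metric is
piecewise smooth. The two copies of $K_N$ form a cell decomposition to
which Lemma \ref{l:interp} and Proposition \ref{p:norm} apply without
change. The reflection commutes with $T$ and $T_N$. Their even and odd
parts are the corresponding operators on $M$ for the absolute and the
relative condition. So Proposition \ref{p:norm} holds on $M$, and with
it Proposition \ref{p:conv}. The remaining arguments are unchanged,
with relative cohomology in the rank formula for the relative
condition.
\end{proof}

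\section*{Appendix A: Proof of the density formula}

We prove Lemma \ref{l:density}. Fix $j$, and let
$\tau\leq\tau'\leq2\tau$ with $\tau$ large. The distribution
$D=\tilde b_j(\tau;\cdot)-\tilde b_j(\tau';\cdot)$ has the form
\eqref{e:bj}, with coefficients $D_{\sigma,\nu}$. By \eqref{e:limit}
and \eqref{e:bjbound}, there is $l_0\geq j$ such that
\begin{equation}\label{e:D}
|D(\chi)|\leq C\tau^{-\theta/2}\|\chi\|_{C^{l_0}},\qquad
\|D_{\sigma,\nu}\|_{C^l}\leq C_l\,\tau^{(n+4)/2}\quad\text{for all }l.
\tag{A.1}
\end{equation}
The point is that the second exponent does not depend on $l$.

We bound the $D_{\sigma,\nu}$ by descending induction on
$\dim\sigma$. Suppose that the coefficients on all faces of dimension
greater than $n'$ are uniformly $O(\tau^{-\gamma'})$, where
$0<\gamma'\leq\theta/2$. Remove their contributions from $D$. What is
left is a distribution $D'$ with
$|D'(\chi)|\leq C\tau^{-\gamma'}\|\chi\|_{C^{l_0}}$.

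Let $\dim\sigma=n'$ and $y_0\in\sigma$, and put
$\delta=\tau^{-\gamma'/(2l_0+2n)}$. Choose $y_1\in\sigma$ within
$O(\delta)$ of $y_0$, with all its barycentric coordinates in $\sigma$
at least $\delta$. Every other face of dimension at most $n'$ omits a
vertex of $\sigma$. It is therefore at distance at least $\delta$ from
$y_1$.

Given $l$, rescaling provides a function $\psi$ on $\sigma$, supported
in a small multiple of the $\delta$-ball about $y_1$, such that
$$\int_\sigma\psi\,f\,dy=f(y_0)\quad\text{for all polynomials $f$ of
degree less than }l,$$
with $\|\psi\|_{L^1}\leq C$ and
$\|\psi\|_{C^i}\leq C\delta^{-n'-i}$. Use the $x_v$ with
$v\notin\sigma$ as transversal coordinates, and put
$$\chi=\psi(y)\,\frac{x^\nu}{\nu!}\,\vartheta(x/\delta),$$
where $\vartheta$ has small support and equals $1$ near $0$. Then
$D'(\chi)=\int_\sigma D_{\sigma,\nu}\,\psi\,dy$, and
$\|\chi\|_{C^{l_0}}\leq C\delta^{-n-l_0}$. By Taylor's formula and
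\eqref{e:D},
$$|D_{\sigma,\nu}(y_0)|\leq
C\tau^{-\gamma'}\delta^{-n-l_0}+C\delta^{\,l}\,\tau^{(n+4)/2}.$$
For large $l$ this is $O(\tau^{-\gamma'/2})$, which completes the
induction step.

Thus all the $D_{\sigma,\nu}$ are uniformly $O(\tau^{-2\gamma})$, with
$\gamma=2^{-n-3}\theta$. Interpolating with a sufficiently high norm
in \eqref{e:D}, they are $O(\tau^{-\gamma})$ in each $C^l$. Summation
over dyadic intervals gives the limits $a_{j,\sigma,\nu}$ and the
stated rate. Each limit is smooth. It is a pointwise limit of local
densities involving only the $j$-jet of $g$, so it is a local density.
\qed

\section*{Appendix B: Proof of Lemma \ref{l:interp}}

Put $h=1/N$. Choose smooth vector fields $Y_1,\dots,Y_L$ which span
$TM$ at every point. For $v\in\R^L$, let $\Phi_v$ be the time-one flow
of $\sum v_iY_i$. Let $\varrho\geq0$ be a smooth function of integral
$1$, supported in the unit ball. Using parallel transport in $E$ along
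the flow lines, define
$$S_hu=\int\varrho(v)\,\Phi_{hv}^*u\,dv .$$
This operator commutes with $d$, and
$\|S_hu-u\|\leq Ch\|u\|_{H^1}$. For small $h$ the map
$v\mapsto\Phi_{hv}(x)$ is a submersion, so $S_hu$ is smooth. On a
simplex $\sms$ of $K_N$, with $U$ a neighbourhood of $\sms$ of size
$Ch$,
\begin{equation}\label{e:smooth}
\sup_\sms|S_hu|\leq Ch^{-n/2}\|u\|_{L^2(U)},\qquad
\sup_\sms|\nabla S_hu|\leq Ch^{-n/2}\|u\|_{H^1(U)} .
\tag{B.1}
\end{equation}

For a smooth form $w$, let $\mathcal Iw$ be the Whitney form with the
same integrals over simplices. By Stokes' theorem $\mathcal I$
commutes with $d$. On each $n$-simplex $\sms$ it reproduces the forms
with constant coefficients. Hence
$$\sup_\sms|\mathcal Iw|\leq C\sup_\sms|w|,\qquad
\sup_\sms|\mathcal Iw-w|\leq Ch\sup_\sms(|w|+|\nabla w|).$$
Set $\Pi_N=\mathcal IS_h$. Then (1) holds. The neighbourhoods $U$ have
bounded overlap, so \eqref{e:smooth} gives (2) for $\alpha=0$ and
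$\alpha=1$. The general case follows by interpolation.

For (3), recall that a Whitney form $u$ is a flat form in the sense of
\cite{Wh}. It can therefore be integrated over Lipschitz chains, with
Stokes' theorem valid and with the integral bounded by $\sup|u|$ times
the mass. Let $C_v(\sms)$ be the chain
$[0,1]\times\sms\ni(\lambda,x)\mapsto\Phi_{\lambda hv}(x)$. It
satisfies
$$\dd C_v(\sms)=\Phi_{hv}(\sms)-\sms-C_v(\dd\sms).$$
If $u$ has degree $i$, define the Whitney $(i-1)$-form $H_Nu$ by
$$\int_\sms H_Nu=-\int\varrho(v)\Big(\int_{C_v(\sms)}u\Big)dv .$$
By smooth approximation, the average of $\int_{\Phi_{hv}(\sms)}u$
against $\varrho$ is $\int_\sms S_hu$. Stokes' theorem on $C_v(\sms)$
now gives $u-\Pi_Nu=dH_Nu+H_Ndu$.

For an $(i-1)$-simplex $\sms$, the chain $C_v(\sms)$ has mass
$O(h^i)$. So $|H_Nu|\leq Ch\sup_U|u|$ on each $n$-simplex. Finally,
Whitney forms satisfy
$\sup_{\sms'}|u|\leq Ch^{-n/2}\|u\|_{L^2(\sms')}$ on every $n$-simplex
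$\sms'$, because up to scaling they lie in finitely many
finite-dimensional spaces. Summing over the simplices gives
$\|H_Nu\|\leq Ch\|u\|$. \qed

\end{document}
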